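\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{ntheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand\bC{\mathbb C}
\newcommand\bT{\mathbb T}
\newcommand\cE{\mathcal E}
\newcommand\cL{\mathcal L}
\newcommand\cR{\mathcal R}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\id{\mathrm{id}}
\newcommand\tr{\mathrm{tr}}

\title{Residually finite-dimensional full quantum group $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

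\begin{abstract}
We prove that for $n\ge 6$ the full $C^*$-algebras of the free unitary and free orthogonal quantum groups $U_n^+$ and $O_n^+$ are residually finite-dimensional. In this range, this answers a question of P. So\l tan; the property was previously known for the dense Hopf $*$-subalgebras.

The same $C^*$-algebras also have the lifting property, and both results hold for the quantum permutation groups $S_N^+$ with $N\ge 36$.
\end{abstract}

\maketitle

\section{Introduction}\label{se.intro}

A $C^*$-algebra is \emph{residually finite-dimensional} (RFD) if its finite-dimensional $*$-representations separate its elements. The definition makes sense for any $*$-algebra, but it is sensitive to completion. For a free group, both the group algebra and the full $C^*$-algebra are RFD \cite{Choi}. For $SL_3(\mathbb Z)$ the first is and the second is not \cite{Bekka}. The algebraic property only asks that each non-zero element of the group algebra survive in some finite-dimensional representation, whereas the analytic one asks that such representations compute its universal norm.

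Among discrete quantum groups, the part of the free groups is played by the duals of Wang's free unitary quantum groups $U_n^+$. In his work on quantum Bohr compactification \cite{Soltan}, So\l tan asked whether the full $C^*$-algebras $C(U_n^+)$ are RFD.

Progress so far has been on the algebraic side. Chirvasitu \cite{Chi15} showed that the Hopf $*$-algebras of $U_n^+$ and of its orthogonal counterpart $O_n^+$ are RFD for $n\ne 3$, and later removed the exception \cite{Chi20}. Brannan, Chirvasitu and Freslon \cite{BCF} did the same for the quantum permutation groups $S_N^+$. The stronger property of inner unitarity is known for $S_N^+$ with $N\notin[6,9]$ by \cite{BCF}, and for $O_n^+$ with $n\ne 3$ by work of Brannan, Elzinga, Harris and Yamashita \cite{BEHY}. Each of these results provides \emph{some} RFD completion of the Hopf $*$-algebra. To my knowledge, the question about the full completion has not been settled for any $n\ge 3$. Our main result (Theorem \ref{th.main}) settles it for all but three values of $n$.

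\begin{ntheorem}
The full $C^*$-algebras $C(U_n^+)$ and $C(O_n^+)$ for $n\ge 6$, and $C(S_N^+)$ for $N\ge 36$, are RFD and have the lifting property.
\end{ntheorem}

So these algebras share with full free group $C^*$-algebras both Choi's theorem and Kirchberg's lifting theorem \cite{Kir94}. The cases $n\le 2$ follow from known results, but the method does not reach $n=3,4,5$ or $5\le N\le 35$.

The proof does not use topological generation, on which the results above rest. It goes through a completion problem instead. We show that a sufficiently sparse, partially filled $N\times N$ magic unitary can be completed to an $N\times N$ magic unitary, at the cost of multiplying the dimension of the underlying space by a fixed factor. We then show that arbitrary magic unitaries can be approximated by such sparse pieces.

Several ingredients have precedents. Cutting a representation down and completing it by doubling is Choi's strategy for free groups. Completions of partial magic unitaries were studied by Banica and Skalski \cite{BS}, and obstructions to the related dilation problem were found in \cite{DDN}. Running a homotopy along a quasicentral approximate unit is an idea of Voiculescu \cite{Voi}; see \cite{Shu} for its use in lifting problems. The passage from $S_{n^2}^+$ to the quantum automorphism group of $M_n$ by way of unitary error bases is taken from \cite{BEHY}.

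Section \ref{se.prel} introduces the algebras and collects the general facts we need. Section \ref{se.main} reduces the theorem to the case of $S_N^+$ and proves it there. It closes with an application to the non-Kac quantum groups $U_Q^+$.

\section{Preliminaries}\label{se.prel}

All $C^*$-algebras are unital, homomorphisms are unital $*$-homomorphisms, free products are full and unital, and `ucp' stands for unital completely positive. We write $P^\perp=1-P$ for a projection $P$, and $B_\infty=\ell^\infty(B)/c_0(B)$.

An \emph{operator} between free modules $B^d$ and $B^k$ over a $C^*$-algebra $B$ is a $k\times d$ matrix over $B$. When checking an identity or an inequality between operators, we represent $B$ faithfully and argue as on a Hilbert space. If $0$ is isolated in or absent from the spectrum of $v^*v$, then the range projection of $v$ is again a matrix over $B$.

\subsection{Free quantum groups}

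The following algebras are due to Wang \cite{Wang95,Wang98}. Their comultiplications will not be needed.

\begin{example}
A matrix $u\in M_n(B)$ is \emph{biunitary} if $u$ and its transpose $u^t$ are unitary. The algebra $C(U_n^+)$ is the universal $C^*$-algebra generated by the entries of an $n\times n$ biunitary, and $C(O_n^+)$ is its quotient by the relations $u_{ij}^*=u_{ij}$. These are the enveloping $C^*$-algebras of the Hopf $*$-algebras called $A_u(n)$ and $B_u(n)$ in \cite{Chi15}.
\end{example}

\begin{example}
We refer to the positions in an $N\times N$ matrix as \emph{cells}, and to its rows and columns as \emph{lines}. A matrix of projections is \emph{submagic} if the entries on each line are mutually orthogonal, and a \emph{magic unitary} if they moreover sum to $1$. The algebra $C(S_N^+)$ is universally generated by the entries of an $N\times N$ magic unitary.
\end{example}

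\subsection{Residually finite-dimensional $C^*$-algebras and liftings}

A separable $C^*$-algebra $A$ has the \emph{lifting property} (LP) if every ucp map from $A$ into a quotient $B/J$ lifts to a ucp map $A\to B$. Let $\cR$ be the class of separable $C^*$-algebras that are RFD and have the LP. We use the following published results.
\begin{itemize}
\item Full $C^*$-algebras $C^*(F_r)$ of finitely generated free groups are RFD \cite{Choi} and have the LP \cite{Kir94}.
\item The free product of two separable $C^*$-algebras is RFD if both are \cite{EL}, and has the LP if both do \cite{Boca}.
\item If $A$ has the LP then so does $M_k(A)$ \cite{Kir93}. The same is clearly true of RFD.
\item For separable $A$, the liftable ucp maps $A\to B/J$ form a point-norm closed set \cite{Arv}.
\end{itemize}

Write $A\preceq A'$ if there is a homomorphism $\rho:A\to A'$ with a ucp left inverse $\psi$. In that case $A'\in\cR$ implies $A\in\cR$. Indeed, $\rho$ is injective, and a ucp map $\phi:A\to B/J$ can be lifted by lifting $\phi\psi$ and composing with $\rho$.

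The criterion we will apply to $C(S_N^+)$ is the following.

\begin{proposition}\label{pr.criterion}
Let $A$ be generated by projections $u_1,\dots,u_r$, put $B=C^*(F_r)$, and let $q:B\to A$ be a surjection. Suppose that for every $\varepsilon>0$ there are a homomorphism $\rho:A\to M_k(B)$ and an isometry $\xi:B\to B^k$ such that $\|q(\xi^*\rho(u_i)\xi)-u_i\|\le\varepsilon$ for all $i$. Then $A\in\cR$.
\end{proposition}
\begin{proof}
Choose $\rho_l,\xi_l$ for $\varepsilon=1/l$, and put $\phi_l=q(\xi_l^*\rho_l(\cdot)\xi_l)$. The induced ucp map $A\to A_\infty$ agrees with the diagonal embedding on the projections $u_i$, which therefore lie in its multiplicative domain. Hence $\phi_l\to\id_A$ pointwise. In particular the $\rho_l$ separate the elements of $A$. Their targets are RFD, so $A$ is too.

The $\phi_l$ lift through $q$, so $\id_A$ has a ucp lift $\sigma:A\to B$. Any ucp map $\phi$ from $A$ into a quotient can now be lifted by lifting $\phi q$ and composing with $\sigma$.
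\end{proof}

\subsection{Pairs of projections}

We record some standard facts about two subspaces that are nearly orthogonal away from their intersection.

\begin{lemma}\label{le.two}
Let $P,Q,E$ be projections in a $C^*$-algebra, with $E\le P$, $E\le Q$ and $\|PQ-E\|\le\beta<1$. Then $W=P\vee Q$ belongs to the algebra, and
\[
(1-\beta)W\le P+Q,\qquad (1-\beta^2)(W-P)\le P^\perp QP^\perp,\qquad \|P^\perp Q^\perp-W^\perp\|\le\beta .
\]
\end{lemma}
\begin{proof}
Put $P_0=P-E$ and $Q_0=Q-E$, so that $\|P_0Q_0\|\le\beta$. The non-zero spectrum of $P_0+Q_0$ is that of $\left(\begin{smallmatrix}P_0&P_0Q_0\\Q_0P_0&Q_0\end{smallmatrix}\right)$, and so lies in $[1-\beta,1+\beta]$. Since $W$ is the support of $P+Q$, it belongs to the algebra and satisfies the first inequality.

The operator $P^\perp QP^\perp=P^\perp Q_0P^\perp$ has support $W-P$, and has the same non-zero spectrum as $Q_0P^\perp Q_0\ge(1-\beta^2)Q_0$. This gives the second inequality. Finally, $x=P^\perp Q^\perp-W^\perp=(W-P)Q^\perp$ satisfies $xx^*=(W-P)-P^\perp QP^\perp\le\beta^2$.
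\end{proof}

\section{Universal quantum group $C^*$-algebras are residually finite-dimensional}\label{se.main}

Our goal in this section is to prove the following.

\begin{theorem}\label{th.main}
The $C^*$-algebras $C(S_N^+)$ for $N\ge 36$, and $C(U_n^+)$ and $C(O_n^+)$ for $n\ge 6$, are RFD and have the lifting property.
\end{theorem}

\begin{remark}\label{re.small}
The algebra $C(S_N^+)$ is commutative for $N\le 3$, and $C(S_4^+)$ embeds in $C(SU(2),M_4)$ by \cite{BC}. These algebras are thus RFD and nuclear, and have the LP by \cite{CE}. By the next proposition, the theorem also holds for $n\le 2$. The gap in between comes from the numerical estimates below.
\end{remark}

We begin by showing that only one of the three families needs attention.

\begin{proposition}\label{pr.reduce}
If $C(S_{n^2}^+)$ belongs to $\cR$, then so do $C(U_n^+)$ and $C(O_n^+)$.
\end{proposition}
\begin{proof}
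Let each of $F,F'$ be either $M_n$ or $\bC^{n^2}$, with its uniform tracial state $\tr$. Call a homomorphism $\alpha:F\to F'\otimes B$ \emph{tracial} if $(\tr\otimes\id)\alpha=\tr(\cdot)1$. Tracial maps are closed under the composition $\alpha'\circ\alpha=(\alpha'\otimes\id)\alpha$. The universal tracial map $\pi$ from $\bC^{n^2}$ to itself has coefficient algebra $C(S_{n^2}^+)$. Let $\alpha:M_n\to M_n\otimes A$ be the universal one for $M_n$. It suffices to prove that
\[
A\preceq M_{n^2}(C(S_{n^2}^+)),\qquad C(U_n^+)\preceq M_n(A)*C(\bT),\qquad C(O_n^+)\preceq M_2(C(U_n^+)).
\]

For the first relation we follow \cite{BEHY}. Let $(w_x)$ be a $\tr$-orthonormal basis of $M_n$ consisting of unitaries, such as the Weyl matrices. Put $\Omega=n^{-1/2}\sum e_i\otimes e_i$, and let $b_x$ be the projection onto $(w_x\otimes 1)\Omega$. The formulas
\[
\omega(a)=\sum_x\delta_x\otimes w_x^*aw_x,\qquad \omega'(\delta_x)=b_x
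\]
define tracial maps $M_n\to\bC^{n^2}\otimes M_n$ and $\bC^{n^2}\to M_n\otimes M_n$. Put $\theta=\omega'\circ\omega$. The teleportation identity $v\otimes\Omega=\frac1n\sum_x(w_x\otimes1)\Omega\otimes w_x^*v$ gives $\theta(a)(v\otimes\Omega)=av\otimes\Omega$ for $v\in\bC^n$. The tracial maps $\omega'\circ\pi\circ\omega$ and $\omega\circ\alpha\circ\omega'$ are classified by homomorphisms
\[
\rho:A\to M_n\otimes C(S_{n^2}^+)\otimes M_n,\qquad \rho':C(S_{n^2}^+)\to M_n\otimes A\otimes M_n .
\]
Then $(\id\otimes\rho'\otimes\id)\rho$ classifies $\theta\circ\alpha\circ\theta$. Its compression by $\Omega\otimes1\otimes\Omega$ is a homomorphism classifying $\alpha$, and hence is the identity of $A$.

For the second relation, observe that a unitary $u\in M_n\otimes B$ is biunitary if and only if $a\mapsto u(a\otimes1)u^*$ is tracial. Indeed, the latter condition says that $u^t(u^t)^*=1$. When it holds, $1-(u^t)^*u^t$ is a projection whose diagonal entries sum to $n-\sum u_{ij}^*u_{ij}=0$, so it vanishes.

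Let $\Sigma\in M_n\otimes M_n$ be the flip, and put
\[
U=\Big(\sum_{k,l}\alpha(e_{kl})_{13}(e_{lk})_2\Big)\Sigma_{12}\in M_n\otimes M_n\otimes A .
\]
The first factor is a homomorphic image of $\Sigma$. So $U$ is unitary, and $U(a\otimes1\otimes1)U^*=\alpha(a)_{13}$. If $z$ is the generator of $C(\bT)$, it follows that $U(1\otimes z)$ is an $n\times n$ biunitary over $M_n(A)*C(\bT)$, and it defines a homomorphism out of $C(U_n^+)$. Conversely, the universal biunitary $u$ yields a homomorphism $A\to C(U_n^+)$, under which $U$ becomes $u_{13}u_{23}^*$. Extend it to $M_n(A)*C(\bT)\to M_n(C(U_n^+))$ by $z\mapsto u$. Then $U(1\otimes z)$ becomes $u_{13}$, so the composite of the two homomorphisms is $x\mapsto1\otimes x$. This has a ucp left inverse.

For the third relation, send the generators of $C(O_n^+)$ to $\left(\begin{smallmatrix}0&u_{ij}\\u_{ij}^*&0\end{smallmatrix}\right)$. A left inverse is obtained by mapping onto $M_2(C(O_n^+))$ and compressing by the vector $(1,1)/\sqrt2$.
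\end{proof}

From here to the end of the proof of Theorem \ref{th.main}, we fix $N\ge36$.

\subsection{Completing submagic matrices}

Let $B$ be a $C^*$-algebra, and let $p=(p_{ij})$ be an $N\times N$ submagic matrix of operators on $H=B^d$. We write
\[
R_i=\sum_jp_{ij},\qquad C_j=\sum_ip_{ij},\qquad D=\sum_{i,j}p_{ij},\qquad r_i=R_i^\perp,\qquad c_j=C_j^\perp .
\]
Thus $\sum r_i=\sum c_j=N-D$.

\begin{definition}\label{def.sparse}
The matrix $p$ is \emph{sparse} if the spectrum of $D$ lies in $[0,2.12]\cup\{N\}$, and for all $i\ne j$ there is a projection $E_{ij}$ below both $R_i$ and $C_j$ with $\|R_iC_j-E_{ij}\|\le 1/32$.
\end{definition}

The first condition splits $H$ into a part on which all lines are already full, and a part on which very little has been filled in.

\begin{theorem}\label{th.complete}
If $p$ is sparse, there are a finitely generated free $B$-module $H'$ and an $N\times N$ magic unitary $(w_{ij})$ on $H\oplus H'$ with $w_{ij}\ge p_{ij}\oplus0$ for all $i,j$.
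\end{theorem}

To fill up the lines on $H$ we have to enlarge the module, and this creates new incomplete lines. The plan is to arrange for the new part of row $i$ to be orthogonal to the new part of column $i$. We can then overlay the matrix with its transpose and finish along the diagonal. The first step distributes the defects $r_i$ and $c_j$ among the off-diagonal cells.

\begin{lemma}\label{le.weights}
If $p$ is sparse, there are operators $a_{ij}$ on $H$ with
\[
a_{ii}=0,\qquad 0\le a_{ij}\le\tfrac1{28},\qquad \sum_ja_{ij}=r_i,\qquad\sum_ia_{ij}=c_j ,
\]
such that the block matrix $\big(a_{ij}-\frac1{N-2}r_ic_j\big)_{i,j}$ has norm at most $\frac27$.
\end{lemma}
\begin{proof}
The hypotheses and the construction are symmetric in rows and columns, so we write out the estimates for rows only. Put $\beta=1/32$ and $\kappa=17/8>2.12/(1-\beta^2)$. For $i\ne j$ let $\nu_{ij}=1-R_i\vee C_j$ and $F_{ij}=r_i-\nu_{ij}$, and put $\nu_{ii}=0$. Each $r_i$ vanishes on the kernel of $N-D$, so $r_iDr_i\le 2.12\,r_i$. Lemma \ref{le.two} therefore gives
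\begin{equation}\label{eq.F}
\|F_{ij}c_j\|=\|r_ic_j-\nu_{ij}\|\le\beta\quad(i\ne j),\qquad \sum_{j\ne i}F_{ij}\le\frac{r_iDr_i}{1-\beta^2}\le\kappa r_i .
\end{equation}

Let $\cY$ be the real Banach space, under the maximum norm, of families $(X,Y)$ of self-adjoint operators $X_i=r_iX_ir_i$ and $Y_j=c_jY_jc_j$ with $\sum X_i=\sum Y_j$. For an array $b$ of self-adjoint operators $b_{ij}=\nu_{ij}b_{ij}\nu_{ij}$, let $\partial b\in\cY$ be its family of row and column sums. In the other direction, define
\[
M(X,Y)_{ij}=\tfrac1N\nu_{ij}T_{ij}\nu_{ij},\qquad T_{ij}=X_i+Y_j-Z,\qquad Z=\tfrac1N\sum X_i=\tfrac1N\sum Y_j .
\]
We claim that $\|\id-\partial M\|\le\frac12$. Suppose that $\|(X,Y)\|\le1$. Since $\frac1N\sum_jr_iT_{ij}r_i=X_i$, we have
\[
X_i-\sum_jM(X,Y)_{ij}=\frac1Nr_iT_{ii}r_i+\frac1N\sum_{j\ne i}\big(r_iT_{ij}r_i-\nu_{ij}T_{ij}\nu_{ij}\big).
\]
The first term has norm at most $3/N$. In the second, write $T_{ij}=X'+Y_j$, where $X'=X_i-Z$ is independent of $j$ and has norm at most $2$. The contribution of $X'$ is
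\[
\frac1N\sum_{j\ne i}\big(F_{ij}X'r_i+r_iX'F_{ij}-F_{ij}X'F_{ij}\big),
\]
of norm at most $6\kappa/N$ by \eqref{eq.F}. The contribution of the $Y_j$ is $\frac1N\sum_{j\ne i}(F_{ij}Y_jr_i+\nu_{ij}Y_jF_{ij})$, of norm at most $2\beta$ because $Y_j=c_jY_jc_j$. The total is at most $\frac{15.75}{36}+\frac1{16}=\frac12$, as claimed.

Hence $\partial M$ is invertible, and its inverse has norm at most $2$. The family $\Delta=(r,c)-\frac1{N-2}\partial\nu\in\cY$ has row components $\frac1{N-2}\big(\sum_{j\ne i}F_{ij}-r_i\big)$, so $\|\Delta\|\le\frac{9}{8(N-2)}$. Put
\[
b=M(\partial M)^{-1}\Delta,\qquad a_{ij}=\frac{\nu_{ij}}{N-2}+b_{ij}.
\]
Then $a$ has zero diagonal and the required line sums. Since $\|M\|\le3/N$,
\[
\|b_{ij}\|\le\frac{27}{4N(N-2)}\le\frac3{16(N-2)} .
\]
It follows that $0\le a_{ij}\le\frac{19}{16\cdot34}<\frac1{28}$. Finally, summing the norms of the entries along a line and using \eqref{eq.F}, the Schur test bounds the norm of the block matrix in the statement by
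\[
\frac{1+(N-1)\beta+27/4}{N-2}\le\frac{1+35/32+27/4}{34}<\frac27 .\qedhere
\]
\end{proof}

Keep these $a_{ij}$. Let $\cE=\bigoplus_{i\ne j}H$, with one summand for each off-diagonal cell, and let $e_i$ and $f_j$ be the projections onto the summands in row $i$ and column $j$. Note that $e_if_i=0$. Define
\[
U:H\to\cE,\quad Ux=(a_{ij}^{1/2}x)_{i\ne j},\qquad P=\sum_ie_iUU^*e_i,\qquad Q=\sum_jf_jUU^*f_j .
\]
The operators $e_iU$ and $f_jU$ are partial isometries with initial projections $r_i$ and $c_j$. So $P$ is a projection commuting with the $e_i$, and $Q$ is a projection commuting with the $f_j$. Moreover, $PU=QU=U$.

\begin{lemma}\label{le.cov}
There is a positive operator $\Gamma$ on $\cE$ such that $\Gamma P=\Gamma Q=0$ and, for all $i$,
\[
e_i\Gamma e_i=e_iP^\perp,\qquad f_i\Gamma f_i=f_iQ^\perp,\qquad e_i\Gamma f_i=0 .
\]
\end{lemma}
\begin{proof}
Since $U^*U=N-D$ has a spectral gap at $0$, the range projection $E$ of $U$ is a matrix over $B$. It lies below $P$ and $Q$. A vector in the range of $P-E$ has the form $\sum e_iUx_i$ with $x_i=r_ix_i$ and $\sum x_i=0$, and its squared norm is $\sum\|x_i\|^2$. The same goes for vectors $\sum f_jUy_j$ in the range of $Q-E$. The inner product of two such vectors is
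\[
\sum_{i,j}\langle x_i,a_{ij}y_j\rangle=\sum_{i,j}\Big\langle x_i,\Big(a_{ij}-\frac{r_ic_j}{N-2}\Big)y_j\Big\rangle .
\]
Thus $\|PQ-E\|\le\frac27$. By Lemma \ref{le.two}, $W=P\vee Q$ is a matrix over $B$, and $W\le\frac75(P+Q)$.

Consider the projections $\ell_i=e_i+f_i$ and $h_i=e_iP^\perp+f_iQ^\perp$. The operator $f_iPf_i$ is diagonal with entries $a_{ki}$, so $h_iPh_i\le\frac1{28}f_iQ^\perp$. Likewise $h_iQh_i\le\frac1{28}e_iP^\perp$. Also $\ell_i-h_i=e_iP+f_iQ\le W$. Therefore
\begin{equation}\label{eq.W}
h_iWh_i\le\tfrac1{20}h_i,\qquad \ell_iW^\perp=h_iW^\perp .
\end{equation}
It suffices to find a positive $\Gamma=W^\perp\Gamma W^\perp$ with $\ell_i\Gamma\ell_i=h_i$ for all $i$.

We have $\sum\ell_i=2$, and for $i\ne j$ the product $\ell_{ij}=\ell_i\ell_j$ is the projection onto the two summands $(i,j)$ and $(j,i)$. Let $\cX$ be the real Banach space, under the maximum norm, of families $X=(X_i)$ of self-adjoint operators with
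\[
X_i=h_iX_ih_i,\qquad \ell_{ij}X_i\ell_{ij}=\ell_{ij}X_j\ell_{ij}\quad(i\ne j).
\]
It contains $(h_i)$, since $\ell_{ij}h_i\ell_{ij}=(1-a_{ij})\oplus(1-a_{ji})$. By \eqref{eq.W}, it also contains $(\ell_iW^\perp TW^\perp\ell_i)$ for every self-adjoint $T$.

A family $X\in\cX$ can be glued to a single operator
\[
\widehat X=\sum_iX_i-\sum_{i<j}\ell_{ij}X_i\ell_{ij},
\]
which satisfies $\ell_i\widehat X\ell_i=X_i$ and $\|\widehat X\|\le3\|X\|$. Furthermore $\ell_i^\perp\widehat X\ell_i=\ell_i^\perp\sum_{j\ne i}\ell_jX_j\ell_{ij}$, so the Cauchy--Schwarz inequality gives
\[
\|\ell_i^\perp\widehat X\ell_i\|\le\Big\|\sum_j\ell_j\Big\|^{1/2}\Big\|\sum_{j\ne i}\ell_{ij}X_j^2\ell_{ij}\Big\|^{1/2}\le\sqrt2\,\|X\| .
\]
Define $\Lambda:\cX\to\cX$ by $\Lambda(X)_i=\ell_iW^\perp\widehat XW^\perp\ell_i$. Then
\begin{align*}
X_i-\Lambda(X)_i&=h_iW\widehat Xh_i+h_i\widehat XWh_i-h_iW\widehat XWh_i,\\
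h_iW\widehat Xh_i&=h_iWh_iX_i+h_iW\ell_i^\perp\widehat Xh_i .
\end{align*}
Since $\|h_iW\|^2\le\frac1{20}$, we obtain
\[
\|\id-\Lambda\|\le2\Big(\frac1{20}+\frac1{\sqrt{10}}\Big)+\frac3{20}<\frac9{10}.
\]
So $\Lambda$ is invertible, with $\|\Lambda^{-1}\|\le10$. The family
\[
\tfrac{39}{40}h_i-\ell_iW^\perp\ell_i=h_iWh_i-\tfrac1{40}h_i
\]
belongs to $\cX$ and has norm at most $\frac1{40}$. It therefore equals $\Lambda(X)$ for some $X$ with $\|\widehat X\|\le\frac34$. The operator $\Gamma=\frac{40}{39}W^\perp(1+\widehat X)W^\perp$ is positive and satisfies $\ell_i\Gamma\ell_i=h_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.complete}]
Define $V:\cE\to H\oplus\cE$ by $Vx=(U^*x,\Gamma^{1/2}x)$. Then $V^*V=UU^*+\Gamma$, so $e_iV^*Ve_i=e_i$ and $f_jV^*Vf_j=f_j$. Hence the operators $q_{ij}=Ve_if_jV^*$ form a submagic matrix on $H\oplus\cE$. Because $\Gamma P=\Gamma Q=0$, we have $\Gamma^{1/2}e_iU=\Gamma^{1/2}f_jU=0$. The line sums of $(q_{ij})$ are thus
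\[
Ve_iV^*=r_i\oplus R_i',\qquad Vf_jV^*=c_j\oplus C_j',
\]
where $R_i'=\Gamma^{1/2}e_i\Gamma^{1/2}$ and $C_j'=\Gamma^{1/2}f_j\Gamma^{1/2}$ are projections. It follows that $p_{ij}'=(p_{ij}\oplus0)+q_{ij}$ is submagic, with row sums $1\oplus R_i'$ and column sums $1\oplus C_j'$. The relation $e_i\Gamma f_i=0$ gives $R_i'C_i'=0$.

Let $J_1,J_2:H\oplus\cE\to H\oplus H\oplus\cE$ be the isometries $J_1(x,y)=(x,0,y)$ and $J_2(x,y)=(0,x,y)$. Set
\[
w_{ij}=J_1p_{ij}'J_1^*+J_2p_{ji}'J_2^*+\delta_{ij}\big(0\oplus0\oplus(1-R_i'-C_i')\big).
\]
Each of the three terms is a projection, and every line of $w$ sums to $1$. Projections that sum to $1$ are mutually orthogonal, so $w$ is a magic unitary. It dominates $p$ on the first copy of $H$.
\end{proof}

\subsection{Lifting Gram matrices}

It remains to produce enough sparse matrices. We do this by prescribing inner products, in terms of which the magic relations become linear.

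Identify $\bC^{N^2}$ with the space of scalar functions on cells. Let $K$ be the span of the indicator functions of lines, let $K_0\subset K$ be the span of their differences, and let $\Pi$ be the projection onto $K_0^\perp$. Consider the following conditions on a self-adjoint $G\in M_{N^2}(B)$:
\begin{enumerate}
\item[(G1)] $G_{ij,kl}=0$ for distinct cells on a common line, $G=\Pi G\Pi$, and $\sum_jG_{1j,1j}=1$;
\item[(G2)] $G\ge\varepsilon\Pi$ for some $\varepsilon>0$.
\end{enumerate}
Suppose they hold, and let $v_{ij}:B\to B^{N^2}$ be the columns of $G^{1/2}$. By (G1), those on a common line have orthogonal ranges, and their sum is an isometry $\xi$ that does not depend on the line. The constant functions lie in $K_0^\perp$, so the diagonal entries of $\Pi$ are positive. Hence $v_{ij}^*v_{ij}=G_{ij,ij}$ is invertible, and so is $(\xi-v_{ij})^*(\xi-v_{ij})=\sum_{l\ne j}G_{il,il}$.

Let $p_{ij}$ and $\mu_{ij}$ be the range projections of $v_{ij}$ and $\xi-v_{ij}$. Then $p$ is submagic, $p_{ij}+\mu_{ij}$ is a projection below both $R_i$ and $C_j$, and
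\begin{equation}\label{eq.xi}
p_{ij}\xi=v_{ij},\qquad \xi^*v_{ij}=G_{ij,ij},\qquad D\xi=N\xi .
\end{equation}

\begin{definition}
The matrix $G$ is \emph{admissible} if it satisfies (G1), (G2) and
\begin{enumerate}
\item[(G3)] $\|D-N\xi\xi^*\|<2.12$, and $\|R_iC_j-p_{ij}-\mu_{ij}\|<1/32$ for all $i,j$.
\end{enumerate}
\end{definition}

If $G$ is admissible, then $p$ is sparse. The norms in (G3) can be computed from any family $(v_{ij})$ with Gram matrix $G$, as two such families differ by a partial isometry.

Given (G1), condition (G2) says that $G+\Pi^\perp$ is positive and invertible. The operators in (G3) arise from $G$ by algebraic operations and continuous functional calculus. Consequently, admissibility is an open condition among the solutions of (G1), is preserved by homomorphisms, and can be checked pointwise over $C([0,1],B)$. For the same reason, if a bounded sequence of solutions of (G1) over $B$ has admissible image over $B_\infty$, then all but finitely many of its terms are admissible.

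\begin{lemma}\label{le.lift}
Let $q:B\to A$ be a surjection of separable $C^*$-algebras. Let $G(\tau)$, $0\le\tau\le1$, be a norm-continuous path of admissible matrices over $A$ such that $G(0)$ has scalar entries. Then $G(1)$ lifts to an admissible matrix over $B$.
\end{lemma}
\begin{proof}
The Bernstein polynomials of the path satisfy (G1), have the same endpoints, and converge to the path uniformly. So we may assume that $G(\tau)=G(0)+\sum_{k=1}^d\tau^kX_k$. The $X_k$ are self-adjoint elements of $\cL\otimes A$, where $\cL\subset M_{N^2}(\bC)$ is the $*$-closed subspace defined by the homogeneous version of (G1). Lift them to self-adjoint elements $\widetilde X_k\in\cL\otimes B$.

Let $(1-s_l)_l$ be an approximate unit of $\ker q$ that is quasicentral in $B$ \cite{Arv}. The matrices
\[
G_l=G(0)+\sum_ks_l^{k/2}\widetilde X_ks_l^{k/2}
\]
satisfy (G1) and lift $G(1)$. The positive contraction $s=(s_l)\in B_\infty$ commutes with $B$ and annihilates $\ker q$. There is thus a homomorphism
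\[
\{f\in C([0,1],A): f(0)\in\bC1\}\to B_\infty,\qquad \tau^kq(b)\mapsto s^kb\quad(k\ge1,\ b\in B).
\]
It sends the admissible matrix $G(\cdot)$ to the class of $(G_l)$. Hence $G_l$ is admissible for large $l$.
\end{proof}

The paths we need all come from a single scalar one. It starts near the Gram matrix of the identity permutation and ends at that of a uniformly random permutation.

\begin{lemma}\label{le.scalar}
There is a continuous family $g=g^s$, $0<s\le1/N$, of admissible matrices over $\bC$ with $g_{ij,ij}=(1-Ns)\delta_{ij}+s$. For $s=1/N$ it satisfies $g_{ij,kl}=\frac1{N(N-1)}$ whenever $i\ne k$ and $j\ne l$.
\end{lemma}
\begin{proof}
Put $m=N-1$, $t=ms$, $y=s/m$ and $z=y(Nt-2)/(N-3)$. Note that
\begin{equation}\label{eq.yz}
0\le y-z=y\,\frac{m-Nt}{N-3}\le\frac s{N-3}.
\end{equation}
Let $g$ be the real symmetric matrix that vanishes at pairs of distinct cells on a common line, and is otherwise given, for distinct $i,j,k,l$, by
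\begin{gather*}
g_{ii,ii}=1-t,\qquad g_{ii,jj}=(1-t)(1-t+y),\qquad g_{ii,jk}=(1-t)Ny,\\
g_{ij,ij}=s,\qquad g_{ij,ji}=g_{ij,jk}=y,\qquad g_{ij,kl}=z .
\end{gather*}
The formulas in the statement follow by substitution. Write $\lambda_{ij}=g_{ij,ij}$; the line sums of $\lambda$ are $1$. The identities
\[
g_{ii,jj}+(N-2)g_{ii,jk}=1-t,\qquad my=s,\qquad g_{ii,jk}+y+(N-3)z=s
\]
show that $g$ maps the indicator of every line to $\lambda$. So (G1) holds, and $\gamma=g-\lambda\lambda^t$ vanishes on $K$.

We claim that $\gamma$ is positive with kernel exactly $K$, and that
\begin{equation}\label{eq.gamma}
\langle x,\gamma x\rangle\le\frac{2N}{N-2}\sum_{i,j}\lambda_{ij}|x_{ij}|^2,\qquad x\in\bC^{N^2}.
\end{equation}
Let $L$ be the space of those $x$ with zero diagonal and zero line sums. For $x\in L$ one computes $(\gamma x)_{ij}=(s+z)x_{ij}-(y-z)x_{ji}$. So $\gamma$ preserves $L$, and its eigenvalues there are $s+y$ and $s+y-2(y-z)$. By \eqref{eq.yz} both lie in $(0,2s]$. The spaces $L$ and $L^\perp$ are orthogonal for both sides of \eqref{eq.gamma}, so it remains to treat $L^\perp$. This space is the direct sum of $K$ and the functions supported on the diagonal.

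For $x\in L^\perp$, write $x_{ij}=b_i+b_j'$ for $i\ne j$, with $\sum b_j'=0$. Then
\[
\sum_{i\ne j}|x_{ij}|^2=N\big(\|b\|^2+\|b'\|^2\big)-\|b+b'\|^2\ge\frac{N-2}2\|b+b'\|^2 .
\]
Modulo $K$, the function $x$ is diagonal, with entries $d-b-b'$, where $d=(x_{ii})_i$. Now $\gamma_{ii,ii}=t(1-t)$ and $\gamma_{ii,jj}=t(1-t)/m^2$. So the matrix $(\gamma_{ii,jj})_{i,j}$ is positive definite, with norm $t(1-t)N/m$. This proves the claims about positivity and the kernel. It also gives
\begin{align*}
\langle x,\gamma x\rangle&\le\frac Nm\,t(1-t)\|d-b-b'\|^2\le\frac Nm\Big((1-t)\|d\|^2+t\|b+b'\|^2\Big)\\
&\le\frac{2N}{N-2}\Big((1-t)\|d\|^2+s\sum_{i\ne j}|x_{ij}|^2\Big),
\end{align*}
which is \eqref{eq.gamma}.

It follows that $g=\gamma+\lambda\lambda^t$ is positive with kernel $K\cap\lambda^\perp=K_0$, which is (G2). By \eqref{eq.xi}, we have $D-N\xi\xi^*=(1-\xi\xi^*)D(1-\xi\xi^*)$. Its norm is therefore that of the Gram matrix of the vectors $\lambda_{ij}^{-1/2}(v_{ij}-\lambda_{ij}\xi)$. By \eqref{eq.gamma}, this is at most $\frac{2N}{N-2}\le\frac{36}{17}<2.12$.

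For the rest of (G3), note that $R_iC_j-p_{ij}=(R_i-p_{ij})(C_j-p_{ij})$ has the same non-zero singular values as the $m\times m$ matrix
\[
\Theta=\big(g_{il,kj}/\sqrt{\lambda_{il}\lambda_{kj}}\,\big)_{l\ne j,\ k\ne i}.
\]
Subtracting $\mu_{ij}$ removes one singular value equal to $1$. If $i=j$, all entries of $\Theta$ are $1/m$, and nothing is left.

If $i\ne j$, list $l=i$ and $k=j$ first, and the other $N-2$ indices in increasing order. Then $\Theta$ is real and symmetric. Its corner entry is $1-t+y$, and the rest of its first row and column is constant. The remaining block has $y/s$ on the diagonal and $z/s$ elsewhere. So $\Theta$ has the eigenvalue $(y-z)/s$ on a subspace of dimension $N-3$, and the eigenvalue $1$ on the vector $(\sqrt{\lambda_{il}})_{l\ne j}$. Taking the trace shows that its last eigenvalue is $(Ns-1)/m$. By \eqref{eq.yz}, we conclude that
\[
\|R_iC_j-p_{ij}-\mu_{ij}\|\le\frac1{N-3}<\frac1{32}.\qedhere
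\]
\end{proof}

We now convolve this family with a magic unitary. The norms in (G3) do not increase, while the uniform end of the path forgets the magic unitary entirely.

\begin{lemma}\label{le.twist}
Let $u$ be an $N\times N$ magic unitary over a $C^*$-algebra $A$. For $0<s\le1/N$, the matrix
\[
G^s_{ij,i'j'}=\sum_{k,k'}u_{ik}\,g^s_{kj,k'j'}\,u_{i'k'}
\]
is admissible over $A$. Moreover, $G^s_{ij,ij}=(1-Ns)u_{ij}+s$ and $G^{1/N}=g^{1/N}$.
\end{lemma}
\begin{proof}
The last two assertions follow from Lemma \ref{le.scalar} and the relations $\sum_ku_{ik}=1$ and $\sum_ku_{ik}u_{i'k}=\delta_{ii'}$.

Let $v_{ij}$, $\xi$, $p_{ij}$ and so on be the objects attached to $g^s$. Then $G^s$ is the Gram matrix of the family $\widetilde v_{ij}=\sum_kv_{kj}\otimes u_{ik}$. Along any line these have orthogonal ranges and sum to $\xi\otimes1$, so (G1) holds. Next, $g^s\ge\varepsilon g^{1/N}$ for some $\varepsilon>0$. The passage from $g^s$ to $G^s$ is conjugation by the unitary $u\otimes1\in M_{N^2}(A)$. Hence $G^s\ge\varepsilon G^{1/N}=\varepsilon g^{1/N}$, which gives (G2).

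The objects attached to the family $(\widetilde v_{ij})$ are
\[
\widetilde p_{ij}=\sum_kp_{kj}\otimes u_{ik},\qquad\widetilde\mu_{ij}=\sum_k\mu_{kj}\otimes u_{ik},\qquad\widetilde R_i=\sum_kR_k\otimes u_{ik},
\]
together with $\widetilde C_j=C_j\otimes1$ and $\widetilde D=D\otimes1$. In particular,
\[
\widetilde R_i\widetilde C_j-\widetilde p_{ij}-\widetilde\mu_{ij}=\sum_k(R_kC_j-p_{kj}-\mu_{kj})\otimes u_{ik}.
\]
For fixed $i$ the $u_{ik}$ are mutually orthogonal projections, so (G3) for $G^s$ follows from (G3) for $g^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.main}]
By Proposition \ref{pr.reduce}, we need only treat $A=C(S_N^+)$. Let $u$ be its generating magic unitary, let $q:B=C^*(F_{N^2})\to A$ be a surjection, and fix $0<s<1/N$.

Lemma \ref{le.twist} provides a path of admissible matrices from the scalar matrix $G^{1/N}$ to $G^s$. By Lemma \ref{le.lift}, $G^s$ lifts to an admissible matrix $G$ over $B$. Let $p$ and $\xi$ be the associated sparse matrix and isometry. Theorem \ref{th.complete} extends $p$ to a magic unitary $w$ over some $M_k(B)$, and $u_{ij}\mapsto w_{ij}$ defines a homomorphism $\rho:A\to M_k(B)$.

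Regard $\xi$ as an isometry into $B^k$. Since $\xi=\sum_lp_{il}\xi$ and $p_{il}\le w_{il}$, we have $w_{ij}\xi=p_{ij}\xi$. Hence, by \eqref{eq.xi},
\[
q(\xi^*\rho(u_{ij})\xi)=q(G_{ij,ij})=(1-Ns)u_{ij}+s .
\]
As $s$ can be arbitrarily small, Proposition \ref{pr.criterion} shows that $A\in\cR$.
\end{proof}

\subsection{On the free unitary quantum groups of non-Kac type}

Let $Q=\mathrm{diag}(q_1,\dots,q_n)$ with all $q_i>0$. Let $C(U_Q^+)$ be the universal $C^*$-algebra generated by the entries of a unitary $u$ for which $Q^{1/2}\overline uQ^{-1/2}$ is also unitary, where $\overline u=(u_{ij}^*)$. It is not RFD unless $Q$ is scalar \cite{Soltan}. The main theorem identifies its largest RFD quotient for most $Q$. The trace argument below is the familiar one for computing Kac quotients; compare \cite{Soltan,DFS}.

\begin{corollary}
Let $n_1,\dots,n_r$ be the multiplicities of the eigenvalues of $Q$, and suppose that none of them is $3$, $4$ or $5$. Then the largest RFD quotient of $C(U_Q^+)$ is the full free product $C(U_{n_1}^+)*\dots*C(U_{n_r}^+)$.
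\end{corollary}
\begin{proof}
The free product is the quotient of $C(U_Q^+)$ by the entries $u_{ij}$ with $q_i\ne q_j$. It is RFD by Theorem \ref{th.main}, Remark \ref{re.small} and \cite{EL}. It remains to see that every finite-dimensional representation $\pi$ kills these entries.

Put $m_{ij}=\tr\,\pi(u_{ij}^*u_{ij})$. The defining relations show that $(m_{ij})$ is doubly stochastic and that $\sum_jm_{ij}q_j^{-1}=q_i^{-1}$. Expanding the square gives $\sum_{i,j}m_{ij}(q_i^{-1}-q_j^{-1})^2=0$. So $\pi(u_{ij})=0$ whenever $q_i\ne q_j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arv}
W.~Arveson. Notes on extensions of $C^*$-algebras. \emph{Duke Math. J.} 44 (1977), 329--355.

\bibitem{BC}
T.~Banica and B.~Collins. Integration over the Pauli quantum group. \emph{J. Geom. Phys.} 58 (2008), 942--961.

\bibitem{BS}
T.~Banica and A.~Skalski. The quantum algebra of partial Hadamard matrices. \emph{Linear Algebra Appl.} 469 (2015), 364--380.

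\bibitem{Bekka}
M.~B. Bekka. On the full $C^*$-algebras of arithmetic groups and the congruence subgroup problem. \emph{Forum Math.} 11 (1999), 705--715.

\bibitem{Boca}
F.~P. Boca. A note on full free product $C^*$-algebras, lifting and quasidiagonality. In \emph{Operator theory, operator algebras and related topics (Timi\c soara, 1996)}, Theta Foundation, 1997. arXiv:1508.03123.

\bibitem{BCF}
M.~Brannan, A.~Chirvasitu and A.~Freslon. Topological generation and matrix models for quantum reflection groups. \emph{Adv. Math.} 363 (2020). arXiv:1808.08611.

\bibitem{BEHY}
M.~Brannan, F.~Elzinga, S.~J. Harris and M.~Yamashita. Crossed product equivalence of quantum automorphism groups of finite dimensional $C^*$-algebras. \emph{Int. Math. Res. Not.} (2023). arXiv:2202.04714.

\bibitem{Chi15}
A.~Chirvasitu. Residually finite quantum group algebras. \emph{J. Funct. Anal.} 268 (2015), 3508--3533.

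\bibitem{Chi20}
A.~Chirvasitu. Topological generation results for free unitary and orthogonal groups. \emph{Internat. J. Math.} 31 (2020). arXiv:1904.03974.

\bibitem{Choi}
M.~D. Choi. The full $C^*$-algebra of the free group on two generators. \emph{Pacific J. Math.} 87 (1980), 41--48.

\bibitem{CE}
M.~D. Choi and E.~G. Effros. The completely positive lifting problem for $C^*$-algebras. \emph{Ann. of Math.} 104 (1976), 585--609.

\bibitem{DFS}
B.~Das, U.~Franz and A.~Skalski. The RFD and Kac quotients of the Hopf $*$-algebras of universal orthogonal quantum groups. arXiv:2012.00416.

\bibitem{DDN}
G.~De las Cuevas, T.~Drescher and T.~Netzer. Quantum magic squares: dilations and their limitations. \emph{J. Math. Phys.} 61 (2020), 111704.

\bibitem{EL}
R.~Exel and T.~A. Loring. Finite-dimensional representations of free product $C^*$-algebras. \emph{Internat. J. Math.} 3 (1992), 469--476.

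\bibitem{Kir93}
E.~Kirchberg. On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras. \emph{Invent. Math.} 112 (1993), 449--489.

\bibitem{Kir94}
E.~Kirchberg. Commutants of unitaries in UHF algebras and functorial properties of exactness. \emph{J. Reine Angew. Math.} 452 (1994), 39--77.

\bibitem{Shu}
T.~Shulman. Homotopy lifting, asymptotic homomorphisms, and traces. arXiv:2508.00125.

\bibitem{Soltan}
P.~M. So\l tan. Quantum Bohr compactification. \emph{Illinois J. Math.} 49 (2005), 1245--1270.

\bibitem{Voi}
D.~Voiculescu. A note on quasi-diagonal $C^*$-algebras and homotopy. \emph{Duke Math. J.} 62 (1991), 267--271.

\bibitem{Wang95}
S.~Wang. Free products of compact quantum groups. \emph{Comm. Math. Phys.} 167 (1995), 671--692.

\bibitem{Wang98}
S.~Wang. Quantum symmetry groups of finite spaces. \emph{Comm. Math. Phys.} 195 (1998), 195--211.

\end{thebibliography}

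\end{document}
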